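\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{{\mathbb K}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title[Maps of finite level over spheres]{On maps of finite level over spheres and the Hopf invariant one problem for finite fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Adams, a fibration over $S^d$ with fibre $S^{d-1}$, $d>1$, can annihilate the fundamental class of the base only if $d=2,4$ or $8$. We show that for every even $d$ this class is annihilated by a fibration whose fibre is a finite complex. Thus the canonical map $\Omega S^d\to K(\Z,d-1)$ factors through a finite complex, in contrast with Weingram's incompressibility theorem for odd $d$. As a consequence we determine, over every field, the connected compact objects in the derived category of a sphere which are summands of the cochain complex of a space of finite level. In characteristic different from two we determine all realizable compact objects. The main tool is a theorem on spherical classes in the complex bordism of $\E_2$-ring spectra.
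\end{abstract}

\maketitle

\section{Introduction}

A map $Y\to X$ makes the singular cochain complex of $Y$ an object of the derived category $\D(C^*(X;\K))$. Kuribayashi \cite{K} attached to such a map its {\it level} in the sense of \cite{ABIM}. For simply-connected $X$, the level is finite exactly when the homotopy fibre has finite dimensional cohomology. He also posed the problem of realizing compact objects by spaces. For $X=S^d$ the indecomposable compact objects, or {\it molecules}, were classified by J{\o}rgensen \cite{J}. It is proved in \cite{K} that, if the characteristic of $\K$ is not $2$, at most two molecules are realized by finite complexes. The second one exists for even $d$ and comes from a map of Hopf invariant two.

The prime $2$ is the delicate part of the problem. Behind it lies the following question.
\begin{quote}
For which $d>1$ is there a fibration $F\to Y\to S^d$, with $F$ a finite complex, such that the fundamental class of $S^d$ pulls back to zero?
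\end{quote}
For odd $d$ there is none, even with mod $p$ coefficients, by a theorem of Weingram \cite{We}. For even $d$ the unit tangent bundle annihilates twice the fundamental class. With $F=S^{d-1}$, the factor two can be removed only for $d=2,4,8$; this is the theorem of Adams \cite{A}. Borel's computations \cite{Bo} show that $Spin(d+1)\to S^d$ annihilates the mod $2$ class when $d$ is a power of two. We know of no earlier example in any other dimension, for instance for $d=6$.

Our main result, Theorem \ref{thm:main}, asserts that such a fibration exists, integrally, for {\it every} even $d$. It follows that $\Omega S^d\to K(\Z,d-1)$ is compressible in the sense of Weingram and of Calder and Williams \cite{CW}. The theorem also gives an answer to the realization problem over spheres which, up to direct summands, does not depend on the field; see Theorem \ref{thm:real}.

The proof is not explicit. Let $W$ be the $d$-connected cover of $S^d$. A skeleton of $W$ annihilates the fundamental class. Its fibre over $S^d$ is infinite, because the generator $x$ of $H_*(\Omega S^d)=\Z[x]$ does not act nilpotently on the homology of the fibre. We lift a power of $x$ to a natural self-map of all modules over the spherical group ring of $\Omega W$. This self-map shows how to attach finitely many further cells, all in the stable range, so that $x$ becomes nilpotent. The lift is provided by Theorem \ref{thm:E2}, which rests on the work of Devinatz, Hopkins and Smith \cite{DHS}, \cite{HS}.

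Section 2 contains the statements. The proofs occupy Sections 3 to 7.

\section{Results}

Throughout, $d>1$ is an integer, $n=d-1$, and $\sigma\in H^d(S^d;\Z)$ is a generator. Fibres are homotopy fibres. A space is called {\it finite} if it has the homotopy type of a finite CW complex. We write $W$ for the fibre of $\sigma:S^d\to K(\Z,d)$.

\begin{thm}\label{thm:main}
Let $d$ be even. There exist a finite connected space $Y$ and a map $\pi:Y\to S^d$ such that the fibre of $\pi$ is finite and $\pi^*\sigma=0$ in $H^d(Y;\Z)$. If $d\geq 6$, then the lift $Y\to W$ can be chosen as highly connected as one wishes.
\end{thm}

\begin{cor}\label{cor:main}
Let $d$ be even.
\begin{enumerate}
\item The map $\Omega\sigma:\Omega S^d\to K(\Z,d-1)$ factors up to homotopy through a finite complex.
\item There is a finite complex $F$ with an element of the Gottlieb group $G_{d-1}(F)$ whose Hurewicz image generates an infinite cyclic direct summand of $H_{d-1}(F;\Z)$.
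\item There is a smooth bundle of closed manifolds over $S^d$ on whose total space $\sigma$ vanishes.
\item If $X$ is a CW complex of dimension at most $d+1$, then each class in $H^d(X;\Z)$ is annihilated by a fibration over $X$ with finite connected fibre.
\end{enumerate}
\end{cor}

We turn to the realization problem. Let $\K$ be a field. We recall from \cite{J} and \cite[Section 2]{K} that each object of the category $\D^c(C^*(S^d;\K))$ of compact DG modules is uniquely a finite sum of molecules. The molecules are the objects
$$
M(i,m)=\Sigma^{-i-mn}Z_m \qquad (i\in\Z,\ m\geq 0),
$$
where $Z_m$ is as in \cite{K}. The cohomology of $M(i,m)$ is $\K$ in degrees $i$ and $i+mn+d$, and zero otherwise. We call an object $M$ {\it connected} if $H^{<0}(M)=0$ and $\dim H^0(M)=1$. A connected compact object has the form
\begin{equation}\label{eq:M}
M\cong M(0,m_0)\oplus M(i_1,m_1)\oplus\cdots\oplus M(i_s,m_s),\qquad i_j\geq 1.
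\end{equation}

\begin{thm}\label{thm:real}
Let $\K$ be any field and let $M$ be as in \eqref{eq:M}. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $M$ is a direct summand of $C^*(Y;\K)$ for some connected space $Y$ of finite level over $S^d$.
\item[(b)] The same holds with $Y$ and the fibre of $Y\to S^d$ both finite.
\item[(c)] Either $m_0=0$, or else $d$ is even, $m_0=1$ and all $m_j$ are odd.
\end{enumerate}
Suppose that {\rm (c)} holds. If $m_0=0$, or $\operatorname{char}\K\neq 2$, or $d\in\{2,4,8\}$, then $M\cong C^*(Y;\K)$ for some finite space $Y$ over $S^d$.
\end{thm}

For $s=0$ and $\operatorname{char}\K\neq 2$ this recovers \cite[Theorem 2.18]{K}.

A class in $MU_*\Lambda$ is {\it primitive} if the two maps $\eta_L,\eta_R:MU_*\Lambda\to (MU\wedge MU)_*\Lambda$ agree on it. Spherical classes are primitive. Theorem \ref{thm:main} depends on the following partial converse.

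\begin{thm}\label{thm:E2}
Let $\Lambda$ be a bounded below $p$-local $\E_2$-ring spectrum whose homotopy groups are finitely generated over $\Z_{(p)}$. Let $z\in MU_t\Lambda$ be primitive, with $t>0$ even. Then some positive power of $z$ lies in the image of $\pi_*\Lambda\to MU_*\Lambda$.
\end{thm}

The paper proceeds as follows. Section 3 prepares a vanishing result, which is used in Section 4 to prove Theorem \ref{thm:E2}. In Section 5 we construct the self-map. Theorem \ref{thm:main} and its corollary are proved in Section 6, and Theorem \ref{thm:real} in Section 7. For structured ring spectra we use the foundations of \cite{L}.

\begin{rem}
Summands cannot be avoided in characteristic $2$. If $C^*(Y;\F_2)\cong M(0,1)$, then the mapping cone of $Y\to S^d$ has cohomology $\F_2[y]/(y^3)$, and so $d\in\{2,4,8\}$ by \cite{A}. For the other even $d$ we do not determine which molecules must accompany $M(0,1)$. Nor does our proof bound the size of the fibre in Theorem \ref{thm:main}.
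\end{rem}

\section{Filtered spectra and vanishing lines}

In this section and the next, spectra are $p$-local and $\Lambda$ is as in Theorem \ref{thm:E2}. For a real number $c$, a spectrum is {\it $c$-connective} if its homotopy groups vanish in degrees less than $c$.

A filtered spectrum $X$ is a sequence $\cdots\to X^{q+1}\to X^q\to\cdots$, and $\gr^qX=X^q/X^{q+1}$. Filtered spectra form a symmetric monoidal $\infty$-category under Day convolution. We put $X(-r)^q=X^{q+r}$ and write $\tau^r:X(-r)\to X$ for the structure map. The filtered sphere $S^i(q)$ corepresents $\pi_iX^q$.

We use the filtered form of the Adams--Novikov spectral sequence; see \cite{GIKR} and \cite{P}. For a spectrum $A$ put
$$
(\nu A)^q=\Tot\,\tau_{\geq q}(A\wedge MU^{\wedge(\bullet+1)}),
$$
where $\tau_{\geq q}$ is the $q$-connective cover. The functor $\nu$ is lax symmetric monoidal, so $\nu\Lambda$ is a filtered $\E_2$-ring. One has $\lim_q(\nu A)^q=0$ and
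$$
\pi_i\gr^q\nu A=\Ext^{q-i,q}_{MU_*MU}(MU_*,MU_*A).
$$
In particular $\pi_q\gr^q\nu A$ is the group of primitives in $MU_qA$. If $A$ is bounded below, then $(\nu A)^q\simeq A$ for $q\ll0$. In that case $\pi_q(\nu A)^q\to\pi_qA$ is onto, and the image of $\pi_q(\nu A)^q\to\pi_q\gr^q\nu A$ is the Hurewicz image.

Let $\cP$ be the mod $p$ Steenrod algebra modulo the two-sided ideal generated by the Bockstein. Let $\cP(m)$ be the finite sub-Hopf algebra generated by $P^1,\dots,P^{p^m}$, where $P^i=Sq^{2i}$ if $p=2$. The next lemma is a version of constructions of Mitchell \cite{Mi} and J.~H.~Smith \cite[Section 4]{HS}.

\begin{lem}\label{lem:V}
For each $m$ there is a nonzero connective finite spectrum $V$, with torsion free homology in even degrees, such that $H^*(V;\F_p)$ is free over $\cP(m)$.
\end{lem}

\begin{proof}
Put $r=m+1$, $k=p^r$ and $U=H^*({\mathbb C}P^k;\F_p)$. The dual of $\cP(m)$ is the coordinate ring of a unipotent infinitesimal group scheme $H$ of height $r$. It is generated by the Milnor elements $\xi_1,\dots,\xi_r$. These are matrix coefficients of $U$, so $H$ embeds in the $r$th Frobenius kernel of $SL(U)$. The Steinberg module $St_r$ is projective over that kernel \cite[II.10.2]{Ja}. Hence it is free over $\cP(m)$.

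As a $GL(U)$-module, $St_r$ is the indecomposable tilting module of highest weight $(p^r-1)(k,k-1,\dots,0)$. This partition is $p$-regular, so $St_r$ is a direct summand of a tensor power $U^{\otimes N}$; see \cite{D}. By Schur--Weyl duality it is cut out by an idempotent of $\F_p[\Sigma_N]$, which lifts to the semiperfect ring $\Z_{(p)}[\Sigma_N]$. Take for $V$ the corresponding summand of $\Sigma^\infty_+({\mathbb C}P^k)^N$.
\end{proof}

\begin{lem}\label{lem:line}
For each $\e>0$ there exist a finite spectrum $V$ with $H_*(V;\Q)\neq0$ and a constant $C$ such that $\pi_i\,\nu(\Lambda\wedge V)^q=0$ whenever $q-i\geq\e i+C$.
\end{lem}

\begin{proof}
Take $V$ from Lemma \ref{lem:V} and let $c$ be the degree of $P^{p^{m+1}}$. The algebra $\cP$ is free over $\cP(m)$, and the two agree in degrees less than $c$. Suppose that a $\cP$-module is $\cP(m)$-free and vanishes below degree $b$. Then the kernel of its minimal free cover is $\cP(m)$-free and vanishes below degree $b+c$. Thus $\Ext_{\cP}^{s,q}(H^*(V;\F_p),\F_p)=0$ for $q<cs$.

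Let $\Lambda$ be $b$-connective. Filter $BP_*(\Lambda\wedge V)=BP_*\Lambda\otimes_{BP_*}BP_*V$ by the powers of the ideal $(p,v_1,v_2,\dots)$. Each quotient is a comodule over the dual of $\cP$, of the form $N\otimes H_*(V;\F_p)$ with $N$ in degrees at least $b$. Filtering $N$ by degree, we see that its $\Ext^{s,q}$ vanishes for $q<cs+b$. In a fixed internal degree the cobar complex consists of finitely generated $\Z_{(p)}$-modules, and our filtration is cofinal with the $p$-adic one. Therefore
$$
\Ext^{s,q}_{BP_*BP}(BP_*,BP_*(\Lambda\wedge V))=0\quad\text{for } q<cs+b.
$$
Choose $m$ with $c-1>1/\e$, and then $C$ large. If $q-i\geq\e i+C$, then $\pi_i$ and $\pi_{i+1}$ of $\gr^{q'}\nu(\Lambda\wedge V)$ vanish for all $q'\geq q$. The filtration is complete, and the result follows.
\end{proof}

We now pass from $V$ to the sphere. The argument adapts that of Hopkins, Palmieri and Smith \cite{HPS}.

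\begin{prop}\label{prop:null}
For each $\e>0$ there exist $r\geq0$ and $C$ with the following property. Let $M$ be a $\nu\Lambda$-module built from finitely many cells $\nu\Lambda\otimes S^i(q)$ with $q-i\geq\e i+C$. Then $f\tau^r$ is null for every module map $f:M\to\nu\Lambda$.
\end{prop}

\begin{proof}
Fix $\e$. Call a finite spectrum $A$ {\it good} if the assertion holds, for some $r$ and $C$, with target $\nu(\Lambda\wedge A)$. The spectrum $V$ of Lemma \ref{lem:line} is good with $r=0$. By the thick subcategory theorem \cite{HS}, a thick subcategory of finite $p$-local spectra which contains $V$ contains the sphere. Good spectra are clearly closed under shifts and retracts. It remains to consider a cofibre sequence $A\to A'\to A''$ in which $A$ and $A''$ are good, with exponents $r$ and $r''$.

Let $N$ be the fibre of $\nu(\Lambda\wedge A')\to\nu(\Lambda\wedge A'')$, and let $Q$ be the cofibre of $\nu(\Lambda\wedge A)\to N$. We claim that $\tau:Q(-1)\to Q$ is null as a module map. Indeed $Q$ is the totalization of a cosimplicial filtered module $Q^\bullet$ over $\tau_{\geq *}(\Lambda\wedge MU^{\wedge(\bullet+1)})$, whose $q$th term has homotopy only in degree $q-1$. Such modules carry a $t$-structure in which an object is connective if its $q$th term is $q$-connective for all $q$. Here $Q^\bullet(-1)$ is connective and $Q^\bullet$ is $(-1)$-truncated. This proves the claim.

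Let $f:M\to\nu(\Lambda\wedge A')$ be given, with $C$ sufficiently large. Then $f\tau^{r''}$ lifts to $N$. Hence $f\tau^{r''+1}$ lifts to $\nu(\Lambda\wedge A)$, and $f\tau^{r''+1+r}$ is null.
\end{proof}

\section{Proof of Theorem \ref{thm:E2}}

The Leibniz rule shows that high powers of $z$ survive to any given page of the Adams--Novikov spectral sequence. To remove all later differentials at once, we use a universal example and homological stability for free $\E_2$-algebras, in the spirit of \cite{GKRW}.

\medskip\noindent
{\it Step 1. The universal example.}
Regard $z$ as an element of $\pi_t\gr^t\nu\Lambda$, and let $\ell\in\pi_{t-1}(\nu\Lambda)^{t+1}$ be its boundary. Rationally every primitive is spherical, so $p^a\ell=0$ for some $a\geq1$. Put $L=S^{t-1}/p^a$ and let $L'$ be the cofibre of the bottom cell $S^{t-1}\to L$. We obtain a map from the arrow $L\to L'$ to the arrow $(\nu\Lambda)^{t+1}\to(\nu\Lambda)^t$ which induces $z$ on cofibres.

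We work with graded filtered spectra $X=(X_N^e)$, where $N\geq0$ is the grading and $e\in\Z$ the filtration. Let $S^i(N,e)$ corepresent $\pi_iX^e_N$. Left Kan extension along $(N,e)\mapsto tN+e$ is a colimit preserving symmetric monoidal functor $u$ to filtered spectra, and $uS^i(N,e)=S^i(tN+e)$.

Let $X$ be concentrated in grading $1$, with $X_1^e=L'$ for $e\leq0$, $X_1^1=L$ and $X_1^e=0$ for $e\geq2$. Let $B$ be the free $\E_2$-algebra on $X$. The map above extends to an $\E_2$-map $uB\to\nu\Lambda$. The bigraded spectrum $\gr B$ is the free $\E_2$-algebra on $S^t$ in bidegree $(1,0)$ and $L$ in bidegree $(1,1)$. We denote the generator of $\pi_t\gr^0B_1$ again by $z$. Note that $B_0=S^0(0)$, that each $\gr^eB_N$ is finite, and that $B^e_N=0$ for $e>N$. We need two more facts.
\begin{enumerate}
\item[(i)] For each $k\geq1$, some positive power $z^{N}$ lifts to $\pi_{tN}(B_N^0/B_N^k)$.
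\item[(ii)] The cofibre of $z:\Sigma^t\gr^eB_{N-1}\to\gr^eB_N$ is $(tN+N/3-2e)$-connective.
\end{enumerate}

For (i), observe that $\gr^eB_N$ is rationally trivial for $e\geq1$. The spectral sequence of $B$ is one of graded commutative rings. Thus $d_j(y^{p^c})=p^cy^{p^c-1}d_j(y)=0$ for any power $y$ of $z$ on the $j$th page and for large $c$.

For (ii), we use F.~Cohen's computation \cite[III, Section 3]{CLM}. The algebra $H_*(\gr B;\F_p)$ is free graded commutative, and polynomial if $p=2$. Its generators are basic Browder brackets of the three classes in $H_*(S^t\vee L;\F_p)$, and classes obtained from these by the operations $\xi$ and $\zeta$. The degree of a generator in $N$ letters is the sum of the degrees of the letters plus $N-1$ or $N-2$, and the latter occurs only if $N\geq3$. The letters from $L$ have degrees $t-1$ and $t$. So every generator other than $z$, of bidegree $(N,e)$, has degree at least $tN+N/3-2e$. This bound is additive and $z$ is a polynomial generator. This proves (ii).

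\medskip\noindent
{\it Step 2. Removing the obstructions.}
Take $r$ and $C$ from Proposition \ref{prop:null} with $\e=1/(12t)$. Fix $k>\max(r,2C)$, and choose $N_0$ as in (i). We construct a left $B$-module $B'$ by attaching finitely many cells to $B$, along maps from modules $B\otimes S^i(N,e)$ with
\begin{equation}\label{eq:cells}
e\geq k,\qquad tN+N/3-2e\leq i<tN,
\end{equation}
in such a way that $\gr^eB'_N$ is $tN$-connective for all $e\geq k$ and $N\leq N_0$. Any module obtained by such attachments still satisfies (ii), by the additivity of the bound.

We use increasing induction on $N$ and, for fixed $N$, decreasing induction on $e\geq k$. There is nothing to do if $N=0$ or if $e$ is large. Let $B'$ denote the module constructed so far. Suppose that the lowest nonzero homotopy group of $\gr^eB'_N$ lies in a degree $i<tN$. Since $\Sigma^t\gr^eB'_{N-1}$ is $tN$-connective, (ii) gives $i\geq tN+N/3-2e$. Since $(B')^{e+1}_N$ is $tN$-connective, the map $\pi_i(B')^e_N\to\pi_i\gr^eB'_N$ is onto. So we may kill this finitely generated group by attachments satisfying \eqref{eq:cells}. They change neither the gradings less than $N$ nor $\gr^{e'}B'_N$ for $e'\neq e$. Repeating this finitely often completes the induction.

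Now $(B')^k_{N_0}$ is $tN_0$-connective, and $B\to B'$ is an equivalence on $\gr^e$ for $e<k$. By (i), $z^{N_0}$ lifts to an element $y\in\pi_{tN_0}(B')^0_{N_0}$.

\medskip\noindent
{\it Step 3. Mapping to $\nu\Lambda$.}
Let $M$ be the fibre of $B\to B'$. It is built from finitely many cells satisfying \eqref{eq:cells}. For such a cell $N<6e$, and hence $i<6te$. Its filtration after applying $u$ is $q=tN+e$, so that
$$
q-i>e\geq e/2+k/2>\e i+C.
$$
Apply Proposition \ref{prop:null} to $\nu\Lambda\otimes_{uB}uM$. It shows that $uB\to\nu\Lambda$ extends over $uB''$, where $B''$ is the cofibre of $M(-r)\to B$. The cells of $M(-r)$ have filtration at least $k-r\geq1$. Hence $(B'')^0\simeq(B')^0$ and $\gr^0B''\simeq\gr^0B$. The element $y$ therefore gives a class in $\pi_{tN_0}(\nu\Lambda)^{tN_0}$ whose image in $\gr^{tN_0}\nu\Lambda$ is $z^{N_0}$. Thus $z^{N_0}$ is spherical.
\hfill\qed

\section{A central self-map}

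In this section $d\geq6$ is even, so that $n=d-1\geq5$ is odd. We write $\Sp[-]=\Sigma^\infty_+$.

Let $S^d\to X$ be a pointed map to a $(d-1)$-connected infinite loop space, with fibre $W_X$. Put $G_X=\Omega^2X$ and $E_X=\Sp[G_X]$, which is an $\E_\infty$-ring. The ring $R_X=\Sp[\Omega W_X]$ is the Thom spectrum of the loop map $\Omega S^d\to BG_X\to BGL_1(E_X)$. Hence it is an $\E_1$-algebra over $E_X$. Since $\Omega S^d$ is the free $\E_1$-space on the pointed space $S^n$, the algebra $R_X$ is obtained from $E_X$ by attaching one $\E_1$-cell of dimension $n$; see \cite{AB}. The attaching class $\iota\in\pi_{n-1}E_X$ is given by the adjoint $S^{n-1}\to G_X$. Consequently $R_X$ has a multiplicative James filtration with quotients $\Sigma^{kn}E_X$, and there is a cofibre sequence of bimodules
\begin{equation}\label{eq:bimod}
\Sigma^nR_X\otimes_{E_X}R_X\longrightarrow R_X\otimes_{E_X}R_X\longrightarrow R_X .
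\end{equation}

Let $\cZ_X$ be the endomorphism spectrum of the bimodule $R_X$. It is an $\E_2$-ring, being the endomorphism ring of the unit of a monoidal category. By \eqref{eq:bimod} there is a fibre sequence
\begin{equation}\label{eq:centre}
\cZ_X\longrightarrow R_X\longrightarrow\Sigma^{-n}R_X,
\end{equation}
in which the first map is a ring map. An element $\zeta\in\pi_t\cZ_X$ defines a natural map $\zeta:\Sigma^tP\to P$ of left $R_X$-modules. All these constructions commute with base change along infinite loop maps under $S^d$.

We apply this to the maps
$$
S^d\longrightarrow\Omega^\infty\Sigma^dMU\longrightarrow K(\Z,d)\longrightarrow *
$$
given by the unit and the Thom class. The three sets of objects are denoted by $(G',E',R',\cZ')$, $(G,E,R,\cZ)$ and $(*,\Sp,R_0,\cZ_0)$. Thus $G=K(\Z,n-1)$, $R=\Sp[\Omega W]$ and $R_0=\Sp[\Omega S^d]$. By \eqref{eq:centre}, $\cZ$ is bounded below and of finite type. Write $H_*(\Omega S^d;\Z)=\Z[x]$, where $x$ has degree $n$. A class in the homotopy or the $MU$-homology of $R'$, $R$, $\cZ'$ or $\cZ$ is called {\it monic} if its image in $\Z[x]$ is a positive power of $x$. The same term is used $p$-locally.

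\begin{prop}\label{prop:zeta}
There is a monic element $\zeta\in\pi_*\cZ$ which acts as zero on the trivial $R$-module $\Sp$.
\end{prop}

We first find a monic class in bordism. Put $\delta=\eta_R-\eta_L$.

\begin{lem}\label{lem:z}
There is a class $z\in MU_{2n}\cZ$ which maps to $x^2$ and whose image $y\in MU_{2n}R$ has the following property: $\delta y$ comes from the reduced group $\widetilde{(MU\wedge MU)}_{2n}G$.
\end{lem}

\begin{proof}
Let $T$ be $MU$ or $MU\wedge MU$. By a theorem of Wilson \cite{Wi}, the integral homology of $G'=\Omega^\infty\Sigma^{d-2}MU$ is torsion free and lies in even degrees. The same then holds for $T_*G'$. Rationally $T_*G'$ is a polynomial ring in which $\iota\neq0$. So $\iota$ is not a zero divisor.

The James filtration gives a multiplicative spectral sequence converging to $T_*R'$, with first page $T_*G'[x]$ and $d^1x=\pm\iota$. As $x$ has odd degree, $d^1(x^{2k})=0$ and $d^1(x^{2k+1})=\pm\iota x^{2k}$. The second page $(T_*G'/\iota)[x^2]$ is even, and the spectral sequence collapses. Thus $T_*R'$ is even, and there is an exact sequence
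\begin{equation}\label{eq:exact}
T_{2n}G'\longrightarrow T_{2n}R'\longrightarrow\Z\cdot x^2\longrightarrow0.
\end{equation}
Choose $y'\in MU_{2n}R'$ over $x^2$. After subtracting an element of $MU_{2n}$, we may assume that $y'$ maps to zero under the augmentation $R'\to\Sp$. By \eqref{eq:exact}, $\delta y'$ comes from the reduced homology of $G'$. Since $MU_{3n}R'=0$, the sequence \eqref{eq:centre} shows that $y'$ lifts to $MU_{2n}\cZ'$. Let $z$ be the image of a lift.
\end{proof}

\begin{lem}\label{lem:nil}
After localization at any prime $p$, the element $\delta y\in(MU\wedge MU)_*R$ is torsion and nilpotent.
\end{lem}

\begin{proof}
Let $\gamma\in\widetilde{(MU\wedge MU)}_{2n}G$ map to $\delta y$. Rationally the reduced homology of $G$ is the ideal generated by $\iota$, and $\iota$ vanishes in $R$. So $\delta y$ is torsion.

By the nilpotence theorem \cite[Theorem 3]{HS}, a homotopy class in a $p$-local ring spectrum is nilpotent if its Hurewicz image in $K(h)$-homology is nilpotent for all $0\leq h\leq\infty$. We have just treated $h=0$. The Hopf algebra $H^*(G;\F_p)$ is primitively generated, so all $p$th powers vanish in $\widetilde H_*(G;\F_p)$. This settles $h=\infty$.

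For $0<h<\infty$ we use a theorem of Ravenel, Wilson and Yagita \cite[Section 1]{RWY}, based on \cite{RW}. For $q\geq1$ and $g=2(1+p+\cdots+p^q)$, there is a map
$$
K(\Z_{(p)},q+2)\longrightarrow\Omega^\infty\Sigma^{g}BP\langle q\rangle
$$
which is injective in $K(h)$-homology. Take $q=n-3$. The target is $(g-1)$-connected, and $g\geq2^{n-1}-2>2n$ because $n\geq5$. So the inclusion of the $2n$-skeleton of $G$ is zero in reduced $K(h)$-homology. The class $\gamma$ comes from this skeleton. By the K\"unneth theorem its Hurewicz image is zero.
\end{proof}

\medskip\noindent
{\it Proof of Proposition \ref{prop:zeta}.}
For $T=MU$ or $MU\wedge MU$, let ${\mathfrak n}_T$ be the kernel of $T_*\cZ\to T_*R$. We claim that ${\mathfrak n}_T^2=0$. By \eqref{eq:bimod}, an element of ${\mathfrak n}_T$ is a bimodule endomorphism of $T\wedge R$ which factors through a shifted free bimodule. It is also zero on homotopy groups. So the composite of two such elements is null.

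Localize at a prime $p$. The elements $\eta_Ly$ and $\delta y$ commute, since both come from the commutative ring $(MU\wedge MU)_*\cZ$. By Lemma \ref{lem:nil} and the binomial theorem, $y^{p^a}$ is primitive for large $a$. Put $w=z^{p^a}$. Then $\delta w$ lies in ${\mathfrak n}_{MU\wedge MU}=MU_*MU\otimes_{MU_*}{\mathfrak n}_{MU}$, and it is a cocycle in the cobar complex of ${\mathfrak n}_{MU}$. The group $\Ext^1_{MU_*MU}(MU_*,{\mathfrak n}_{MU})$ is torsion. Hence $c\,\delta w=\delta v$ for some $c\geq1$ and $v\in{\mathfrak n}_{MU}$. By the claim,
$$
\delta(w^c-w^{c-1}v)=(\eta_Lw)^{c-1}(c\,\delta w-\delta v)=0.
$$
So $w^c-w^{c-1}v$ is a monic primitive of even degree. Theorem \ref{thm:E2} now gives a monic element of $\pi_*\cZ_{(p)}$.

Let $a_N\Z\cdot x^N$ be the image of $\pi_{nN}\cZ$. Then $a_{kN}$ divides $a_N^k$. We have shown that for each $p$ there is $N_p\geq1$ with $p\nmid a_{N_p}$. In particular $a_{N_2}\neq0$. Let $N$ be the product of $N_2$ and of the $N_p$ for $p\mid a_{N_2}$. Then $a_N=\pm1$, so there is a monic element $\zeta\in\pi_{nN}\cZ$.

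The $R$-module $\Sp$ is restricted from $R_0=R\otimes_E\Sp$. So the action of $\zeta$ on it comes from an $R_0$-linear endomorphism of positive degree. Such endomorphisms form the stable cohomotopy ring of $S^d_+$, which is a square zero extension of $\pi_*\Sp$. By Nishida's theorem \cite{N} the action is nilpotent. Replace $\zeta$ by a power.
\hfill\qed

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

For $d=2$ and $4$ the Hopf fibrations prove the theorem. We assume that $d\geq6$ and keep the notation of Section 5.

For a space $Y$ over $W$, let $\widetilde Y$ be the fibre of $Y\to W$, and let $P(Y)$ be the $R$-module $\Sp[\widetilde Y]$. The functor $P$ preserves homotopy colimits, $P(*)=R$ and $P(W)=\Sp$. If $Y$ is a CW complex, then $P(Y)$ has one free cell for each cell of $Y$. Let $\Phi(Y)$ be the fibre of $P(Y)\to\Sp$. Its underlying spectrum is $\Sigma^\infty\widetilde Y$.

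\begin{lem}\label{lem:attach}
Suppose that $\widetilde Y$ is $(b-1)$-connected, with $b\geq2$. Let $T$ be an $R$-module built from finitely many free cells of dimensions in $[b,2b-1]$, and let $T\to\Phi(Y)$ be a module map. Then one can attach finitely many cells to $Y$ to obtain a space $Y'$ over $W$ such that $\widetilde{Y'}$ is $(b-1)$-connected and $P(Y')$ is the cofibre of $T\to P(Y)$.
\end{lem}

\begin{proof}
The first cell $\Sigma^kR\to T$ determines a class in $\pi_k\Sigma^\infty\widetilde Y$. By the Freudenthal theorem it comes from a map $S^k\to\widetilde Y$. This is a map $S^k\to Y$ together with a null-homotopy in $W$, so it defines a space $Y_1=Y\cup D^{k+1}$ over $W$. The space $\widetilde Y_1$ is $(b-1)$-connected, and $\Phi(Y_1)$ is the cofibre of $\Sigma^kR\to\Phi(Y)$. We obtain a map $T/\Sigma^kR\to\Phi(Y_1)$ and conclude by induction.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{thm:main}.}
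Let $\zeta\in\pi_t\cZ$ be as in Proposition \ref{prop:zeta}. Choose $a\geq2$ and put
$$
m=2at+t+2,\qquad b=2at+1.
$$
Give $W$ a CW structure with finite skeleta $W^{(k)}$. Put $P=P(W^{(m)})$, $P'=P(W^{(at)})$ and $\Phi=\Phi(W^{(m)})$, and let $\kappa:\Phi\to P$ be the canonical map. We use two observations.
\begin{enumerate}
\item[(i)] For any module map $f$ with target $P$, the map $\zeta f$ lifts to $\Phi$. Indeed $\zeta$ is natural and is zero on $\Sp$.
\item[(ii)] Any map to $\Phi$ from a cell module of dimension less than $m$ is null. Indeed $\Phi$ is $(m-1)$-connected.
\end{enumerate}
Consider the cofibre sequence
$$
P'\longrightarrow P\stackrel{\rho}{\longrightarrow}Q\stackrel{\partial}{\longrightarrow}\Sigma P'.
$$
By (i), the map $\zeta^a:\Sigma^{at}P\to P$ lifts to $\Phi$. By (ii), the lift is null on $\Sigma^{at}P'$. So there is a map $g:\Sigma^{at}Q\to\Phi$ with $\kappa g\circ\Sigma^{at}\rho=\zeta^a$.

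Likewise the composite $\Sigma^tP'\stackrel{\zeta}{\to}P'\to P$ is null. So there is a map $h_0:\Sigma^{t+1}P'\to Q$ with $\partial h_0=\Sigma\zeta$. The source of $\Sigma^{at}h_0$ has dimension at most $2at+t+1<m$, and hence $g\circ\Sigma^{at}h_0=0$. Put
$$
h=\Sigma^{at}h_0\circ\zeta^a:\Sigma^{2at+t+1}P'\longrightarrow\Sigma^{at}Q,
$$
and let $T$ be the cofibre of $h$. Then $g$ extends to a map $g':T\to\Phi$. The cells of $T$ have dimensions in $[2at+1,\,3at+t+2]$, which is contained in $[b,2b-1]$.

We now invert $\zeta$. The map $\Sigma^{at}\partial\circ h$ is a power of $\zeta$, so it becomes an equivalence. Hence the composite $\Sigma^{at}P\to\Sigma^{at}Q\to T$ becomes an equivalence. Its composite with $\kappa g'$ is $\zeta^a$. Therefore $\kappa g':T\to P$ becomes an equivalence. By Lemma \ref{lem:attach} there is a finite complex $Y$ over $W$ such that $\widetilde Y$ is $(b-1)$-connected and
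$$
P(Y)[\zeta^{-1}]=0.
$$

Let $\pi:Y\to W\to S^d$ be the composite and $F$ its fibre. Clearly $\pi^*\sigma=0$. There is a fibration $\widetilde Y\to F\to K(\Z,n)=BG$. So $F$ is simply-connected and
$$
H_*(F;\Z)=\pi_*(P(Y)\otimes_EH\Z).
$$
The spectrum $P(Y)\otimes_EH\Z$ is a finite cell module over $R\otimes_EH\Z$, whose homotopy ring $\Z[x]$ is noetherian. So $H_*(F;\Z)$ is finitely generated over $\Z[x]$. Since $\zeta$ is monic, this module vanishes when $x$ is inverted. It is therefore a finitely generated abelian group, and $F$ is finite. As $a$ is arbitrary, the last assertion of the theorem follows as well.
\hfill\qed

\medskip\noindent
{\it Proof of Corollary \ref{cor:main}.}
A lift $Y\to W$ induces a map $F\to K(\Z,n)$ whose composite with the connecting map $\Omega S^d\to F$ is $\pm\Omega\sigma$. This gives (1). It also gives (2), since the image of the connecting homomorphism of a fibration lies in the Gottlieb group of the fibre \cite{G}.

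By the closed fibre smoothing theorem of Casson and Gottlieb \cite{CG}, the product of $Y$ with a suitable torus is fibre homotopy equivalent to a smooth bundle of compact manifolds over $S^d$. Its fibrewise double proves (3). For (4), each class in $H^d(X;\Z)$ is induced from $\sigma$ by a map $X\to S^d$, and we pull back $\pi$.
\hfill\qed

\section{Realization of compact objects in $\D^c(C^*(S^d;\K))$}

Put $A=C^*(S^d;\K)$. For a DG $A$-module $M$, the triangle $\Sigma^{-d}\K\to A\to\K$ gives a natural operator $\theta$ of degree $-n$ on $H^*(M\otimes_A^{\rm L}\K)$. Its kernel and its shifted cokernel make up $H^*(M)$. Hence for $M=M(i,m)$ the operator consists of a single string
$$
e_m\mapsto e_{m-1}\mapsto\cdots\mapsto e_0\mapsto0,\qquad\deg e_j=i+jn.
$$
So a compact object is determined by this graded $\K[\theta]$-module, and its molecules correspond to the strings. Let $F$ be the fibre of a map $Y\to S^d$. By the Eilenberg--Moore theorem, the module attached to $C^*(Y;\K)$ is $H^*(F;\K)$, and $\theta$ is the Wang derivation up to sign. The level of $Y$ is finite if and only if $\dim H^*(F;\K)<\infty$; see \cite[Section 3]{K}.

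The following lemma is a cohomological form of Weingram's theorem \cite{We}. We include a proof, by the classical divisibility argument, because $F$ need not be finite dimensional; compare \cite{Z}.

\begin{lem}\label{lem:W}
Put $k=n$ if $n$ is even and $k=2n$ if $n$ is odd. If $\dim H^*(F;\K)<\infty$, then every map $\omega:\Omega S^d\to F$ is zero on $H^k(-;\K)$.
\end{lem}

\begin{proof}
Let $w$ generate $H^k(\Omega S^d;\Z)$. Then $w^j$ is $j!$ times a generator. In characteristic zero $w$ is not nilpotent, which gives the result. So we may assume that $\K=\F_p$ and that $\omega^*v$ is the reduction of $w$ for some $v\in H^k(F;\F_p)$.

Let $F'\to F$ be the pullback along $v$ of the fibration $K(\Z,k)\to K(\Z/p,k)$. The map $w:\Omega S^d\to K(\Z,k)$ factors through $F'$. Suppose that $H^*(F;\F_p)$ vanishes above degree $N$. Then the image of $H_*(F';\Z/p^j)$ lies in the $N$th term of the Serre filtration of $H_*(K(\Z,k);\Z/p^j)$. The reduced integral homology groups of $K(\Z/p,k)$ are finite $p$-groups. So there is $c$, independent of $j$, such that $p^c$ carries this term into the image of the homology of the fibre. The fundamental class of $K(\Z,k)$ is divisible by $p$ on the fibre, and thus its $j$th power vanishes there modulo $p^j$. Evaluating $w^j$ on a generator, we find that $p^j$ divides $p^cj!$ for all $j$. For $j=p^a-1$ the $p$-adic valuation of $j!$ is at most $j-a$. This is a contradiction for $a>c$.
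\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{thm:real}.}
Clearly (b) implies (a).

We show that (a) implies (c). Condition (c) passes to connected summands, so we may assume that $M=C^*(Y;\K)$. The connecting map $\omega:\Omega S^d\to F$ commutes with the Wang derivations. Hence $\theta^jv=1$ implies $\omega^*v\neq0$. By Lemma \ref{lem:W}, $m_0=0$ if $d$ is odd and $m_0\leq1$ if $d$ is even. Suppose that $m_0=1$, and choose $u\in H^n(F;\K)$ with $\theta u=1$. As $n$ is odd, $\theta(uv)=v-u\theta v$ and $\theta^2(uv)=u\theta^2v$. If there were a string $e_{2j}\mapsto\cdots\mapsto e_0$, then
$$
\theta^{2j+1}(ue_{2j})=\theta(ue_0)=e_0.
$$
This is impossible, since the string is a direct summand. So all $m_j$ are odd.

Now assume (c). Let $N$ be the $\K[\theta]$-module attached to $\bigoplus_{j\geq1}M(i_j,m_j)$.

Suppose first that $m_0=0$. Let $F$ be a wedge of spheres, one for each element of the strings of $N$. Choose $f:\Sigma^nF\to F$ inducing $\theta$. Since $F$ is a suspension, we have a clutching map
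$$
S^n\times F\longrightarrow S^n_+\wedge F\simeq F\vee\Sigma^nF\stackrel{(1,f)}{\longrightarrow}F.
$$
It defines a fibration over $S^d$ with finite fibre $F$, finite total space and Wang module $\K\oplus N$. This realizes $M$ and proves (b) in this case.

Suppose next that $d$ is even, $m_0=1$ and $m_j=2k_j+1$. Let $Y_0\to S^d$ be given by Theorem \ref{thm:main}, with fibre $F_0$. As $\sigma$ vanishes on $Y_0$, we have $1\in\operatorname{im}\theta$. By the first part of the proof, $H^*(F_0;\K)$ has a direct summand $U$ with basis $1,u$ and $\theta u=1$. Let $Y_1\to S^d$ be the fibration just constructed for $\K\oplus N$, and put $Y=Y_0\times_{S^d}Y_1$. This space and its fibre are finite, and its Wang module has the summand $U\oplus(U\otimes N)$. On each string of $N$ define an operator $\lambda$ by $\lambda e_{2j}=e_{2j+1}$ and $\lambda e_{2j+1}=0$. Then $\theta\lambda+\lambda\theta=1$. So the map
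$$
U\otimes N\longrightarrow N,\qquad 1\otimes v\mapsto v,\quad u\otimes v\mapsto\lambda v,
$$
is a $\K[\theta]$-linear retraction. Thus $M$ is a summand of $C^*(Y;\K)$, which proves (b).

Finally assume in addition that $\operatorname{char}\K\neq2$ or that $d\in\{2,4,8\}$. Choose $\phi:S^{2d-1}\to S^d$ with Hopf invariant nonzero in $\K$. By \cite[Proposition 2.17]{K}, restriction of scalars along $\phi^*$ preserves compact objects. The molecule $M(i,k)$ over $S^{2d-1}$ has cohomology in degrees $i$ and $i+(2k+1)n+d$. So it restricts to the molecule $M(i,2k+1)$ over $S^d$. By the case $m_0=0$, there is a finite space over $S^{2d-1}$ which realizes $M(0,0)\oplus\bigoplus_jM(i_j,k_j)$. Regarded as a space over $S^d$, it realizes $M$.
\hfill\qed

\end{document}
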